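\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\newtheorem{rem}[teo]{Remark}
\newtheorem{exa}[teo]{Example}
\newcommand{\proj}{\mathbb{P}}
\newcommand{\cpx}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\epsilon}
\numberwithin{equation}{section}

\begin{document}
\title{Stable and unstable rational surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We determine which rational surfaces carry a constant scalar curvature K\"ahler metric in some K\"ahler class, apart from one explicit family of blowups of $\proj^1\times\proj^1$ over a single line. Outside this family, and apart from $\proj^1\times\proj^1$ itself, such a metric exists if and only if the cone of curves is not generated by a section and the fibre components of a ruling. Arbitrary infinitely near points are allowed.
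\end{abstract}

\section{Introduction}
This paper studies which smooth projective rational surfaces admit a constant scalar curvature K\"ahler (cscK) metric in \emph{some} K\"ahler class.

Every K\"ahler surface of non-negative Kodaira dimension admits one, by the existence of such metrics on minimal models \cite{JSS} and the blowup theorem of Arezzo and Pacard \cite{AP}. Shu \cite{Shu} settled the question up to deformation. For individual ruled surfaces there are sufficient conditions in terms of parabolic bundles \cite{LSin,RS}, and Sj\"ostr\"om Dyrefelt \cite{SD} has recently shown that every projective surface has some cscK blowup. In the other direction, a non-reductive automorphism group obstructs all classes (see \cite{Lev}). Ross--Thomas \cite{RT} and Stoppa \cite{Sto} obstruct particular classes; in \cite{Sto} these are the classes in which a Chow unstable cycle is blown up with small exceptional divisors. The uniform Yau--Tian--Donaldson correspondence \cite{Li,BJY,DZ,Tru} turns the problem for each polarisation into an algebraic one, but does not say which surfaces have a stable polarisation.

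By a \emph{surface} we mean a smooth projective rational surface over $\cpx$. A \emph{ruling} is a morphism to $\proj^1$ with general fibre $\proj^1$, and $X$ \emph{dominates} $S$ if there is a birational morphism $X\to S$. We write $S_6$ for the blowup of $\proj^2$ at three non-collinear points.

\begin{defi}
A section $\sigma$ of a ruling of $X$ is \emph{non-positive} if the cone of curves of $X$ is generated by $\sigma$ and the components of the fibres.
\end{defi}

This is a single inequality which can be read from the singular fibres (Lemma \ref{cone}). The name follows Galindo, Monserrat and Moreno-\'Avila \cite{GM,GMM}, who studied this condition for surfaces defined by a valuation.

\begin{defi}
A surface is \emph{special} if it has all of the following properties: it is an iterated blowup of $\proj^1\times\proj^1$ whose centres all lie over one line $\proj^1\times\{pt\}$; it does not dominate $S_6$; and it has two different rulings with at least two singular fibres each.
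\end{defi}

\begin{teo}\label{main}
Let $X\neq\proj^1\times\proj^1$ be a surface which is not special. Then $X$ admits a cscK metric if and only if no ruling of $X$ has a non-positive section.
\end{teo}

This follows from two results which do not exclude special surfaces. Call a ruled surface with a section $\sigma$ \emph{critical} if $\sigma^2<0$ on every relatively minimal model, and $\sigma$ is not non-positive but becomes so when any $(-1)$-curve in a fibre is contracted.

\begin{teo}\label{unstable}
If $X\neq\proj^1\times\proj^1$ has a non-positive section, then every polarisation of $X$ is K-unstable and no K\"ahler class contains a cscK metric.
\end{teo}

\begin{teo}\label{stable}
A surface which dominates $S_6$ or a critical surface admits a cscK metric.
\end{teo}

\begin{cor}\label{chow}
Let $X$ be a non-special surface without holomorphic vector fields. Then $X$ has a K-semistable polarisation if and only if it has an asymptotically Chow stable one, if and only if it has a cscK metric.
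\end{cor}

\begin{rem}
The classification is not complete. We do not decide the special surfaces to which neither \ref{unstable} nor \ref{stable} applies, and we do not claim that \ref{main} extends to them.
\end{rem}

\begin{exa}
An iterated blowup of $\proj^2$ is cscK as soon as three of its centres are non-collinear points of $\proj^2$, whatever happens at the infinitely near points.
\end{exa}

\begin{exa}\label{pq}
Let $2\le p<q$ be coprime. On the minimal resolution of $\proj(1,p,q)\supset\cpx^2$ blow up $r$ successive points. Take the first on the line at infinity and each later one on the last exceptional curve, always away from the nodes of the boundary. The result admits a cscK metric if and only if $r>pq$, wherever the points are chosen.
\end{exa}

Contracting a $(-1)$-curve in a fibre of a critical surface gives a surface on which every class is strictly unstable. So the classes in \ref{stable} are not found by making exceptional divisors small. We find them on a wall where the surface degenerates to a union of $\cpx^*$-surfaces, and then cross this wall.

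Section \ref{config} expresses the Donaldson--Futaki invariant through Zariski decompositions. Sections \ref{fibres} and \ref{destab} prove \ref{unstable}. The remaining results are proved in sections \ref{bound}--\ref{blowup}. Our convex functions on polygons and our functions $\Theta$ are modelled on Donaldson's toric functional \cite{Dtoric} and on the momentum profiles of \cite{HS,ACGT}, although our surfaces usually have no symmetry.

\medskip
\noindent\textbf{Notation.} Pullbacks are usually omitted. The fibre class is $F$, and $\F_n$ is the $n$-th Hirzebruch surface. K\"ahler classes are the same as ample real classes $L$, and we put $A=-2K\cdot L/L^2$.

\section{Test configurations coming from nef divisors}\label{config}
\begin{defi}
A \emph{path} for $(X,L)$ is a family $(N_\la)_{\la\le0}$ of effective real divisors on a surface $Y$ dominating $X$, such that $N_\la=0$ for $\la\ll0$, each coefficient is convex and piecewise linear in $\la$, and $P_\la=L-N_\la$ is nef. With $B_\la$ the reduced support of $N_\la$, set
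\begin{equation}\label{MJ}
M=\int_{-\infty}^0\Big((K_Y+B_\la)\cdot P_\la+\frac A2P_\la^2\Big)d\la,\qquad
J=\frac12\int_{-\infty}^0(L^2-P_\la^2)\,d\la .
\end{equation}
\end{defi}

These numbers do not change on blowing up $Y$. A divisorial filtration \cite{BJ} is given by finitely many conditions $\ord_{E_j}s\ge kc_j(\la-\la_j)$ on sections $s$ of $kL$, together with an upper bound on $\la$. After shifting its top level to $0$, the nef parts of the corresponding Zariski decompositions form a path. Conversely, the linear pieces of the coefficients of a path define such a filtration.

\begin{lemma}
Up to the factor $L^2/2$, the numbers $M$ and $J$ are the non-Archimedean Mabuchi and $J$ functionals of the filtration.
\end{lemma}
\begin{proof}
The mean level is $\mathcal E=\int(P_\la^2/L^2-1)\,d\la$, which gives the claim for $J$. By \cite{BJ} the Mabuchi functional is the integral of the log discrepancy $A_X$ against the Monge--Amp\`ere measure, plus the derivative of the energy of this measure as $L$ moves in the direction $K_X$. The energy is the Legendre transform of $\mathcal E$ in the levels. So the mass at $\ord_{E_j}/c_j$ is $\partial\mathcal E/\partial\la_j$, and the second term is the derivative of $\mathcal E$ in the direction $K_X$. The differential of the volume at a big class is twice its nef part. Hence the functional equals
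\[\frac2{L^2}\int\Big(\sum_{E\subset B_\la}A_X(E)\,E\cdot P_\la+K_X\cdot P_\la+\frac A2P_\la^2\Big)d\la .\]
An exceptional curve $E\not\subset B_\la$ has $0\le P_\la\cdot E=-N_\la\cdot E\le0$, and \eqref{MJ} follows.
\end{proof}

\begin{lemma}\label{obstruct}
If $M<0$ for some path, then $L$ contains no cscK metric, and $L$ is K-unstable if it is rational.
\end{lemma}
\begin{proof}
Stop the path slightly early, so that $P_0$ is big. The formula just proved is continuous in $L,c_j,\la_j$, so we may approximate these by rational data. Add a small ample class to $L$, keeping $N_\la$ fixed. Then the $P_\la$ at the breakpoints are semiample, and the ideals of the corresponding $N_\la$ form a flag ideal. It defines a test configuration with the given path, whose Donaldson--Futaki invariant after base change is a positive multiple of $M$ \cite{BHJ}. The normalised invariants stay away from zero during the approximation. By Donaldson's bound \cite{Dcal} the Calabi functional is then bounded away from zero in rational classes tending to $L$. This is impossible if $L$ is cscK.
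\end{proof}

If $\T=\cpx^*$ acts, let $J_\T$ denote the infimum of $J$ over the twists of an invariant filtration by $\T$.

\begin{lemma}\label{exist}
\begin{enumerate}
\item If $M\ge\delta J$ for all paths and some $\delta>0$, then $X$ is cscK and has no holomorphic vector fields.
\item Let $\T=\cpx^*$ be a maximal torus of $\Aut(X)$ on which the Futaki invariant of $L$ vanishes. Suppose that there are $\delta>0$ and rational classes $L_\nu\to L$ such that $M\ge\delta J_\T-o(1)J$ for all invariant paths of $L_\nu$. Then $L$ contains a cscK metric.
\end{enumerate}
\end{lemma}
\begin{proof}
The hypothesis in (1) is divisorial stability. It is open in the ample cone \cite{BJ}, and in a rational class it implies coercivity of the K-energy \cite{Li}. Apply \cite{CC}.

For (2) we use the following results of Li \cite{Li} in the classes $L_\nu$. An $S^1$-invariant geodesic ray with finite Mabuchi slope is maximal. Its slope is at least the Mabuchi functional of its non-Archimedean limit. That limit can be approximated by invariant divisorial filtrations with $M,J,J_\T$ converging. So our inequality holds for the slopes of all invariant rays.

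The modified K-energy of $L_\nu$ is $\T$-invariant and convex along geodesics. It differs from the K-energy by at most $o(1)(J+1)$, because the extremal field tends to zero. The usual construction of a destabilising ray from potentials minimising $J$ in their orbits \cite{Li} now shows that it is at least $\delta'J_\T-C_\nu$ on invariant potentials, with $\delta'>0$ independent of $\nu$.

View the K-energy as a function of the normalised volume form. Restrict it to the set $\mathcal S$ of smooth invariant volume forms whose energy with respect to $L$ is within $1$ of the infimum on their $\T$-orbit. Energies with respect to nearby classes are uniformly comparable \cite{BJs}. So on $\mathcal S$ the K-energy of $L_\nu$ has coercivity threshold bounded below by a positive constant. By \cite[Theorem 5.5]{BJs} the threshold of any fixed functional plus the $K_X$-twisted energy is continuous in the class. Apply this to the entropy on $\mathcal S$, extended by $+\infty$. The K-energy of $L$ is then coercive on $\mathcal S$. It is $\T$-invariant, hence coercive modulo $\T$, and \cite{CC,He} give the metric.
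\end{proof}

\section{The tree of a singular fibre}\label{fibres}
Fix a ruling of $X$ with $k$ singular fibres, indexed by $b$, and a section $\sigma$ with $\sigma^2=-n$. We recall some facts about the dual tree of a fibre; compare \cite{FJ}.

Let $m_v$ be the multiplicity of a component $v$. The \emph{top} component is the one meeting $\sigma$. Give the edge $vw$ length $1/(m_vm_w)$, and let the \emph{depth} $d(v)$ be the distance from the top. We say that $u$ is \emph{above} $v$ if it lies between $\sigma$ and $v$, and write $u\wedge v$ for the lowest point above both. Blowing up nodes subdivides edges. Blowing up over the point where $\sigma$ meets the fibre adds a half-line of negative depth above the top. Every point of rational depth is a component on some such blowup $Y$.

Choose rational $n_b$ with $\sum n_b=n$ and call $s=n_b-d$ the \emph{height}. For a function $\varphi$ on the tree, the divisor $\sum m_u\varphi(u)\,u$ meets $v$ in $1/m_v$ times the sum of the outgoing slopes of $\varphi$ at $v$. Put
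\[W_v=\sum_um_u\,s(u\wedge v)\,u,\qquad W_\mu=\int W_v\,d\mu(v),\qquad Z_{\mathbf v}=\sigma+\sum_bW_{v_b},\]
where $\mathbf v$ consists of one component $v_b$ of each singular fibre. Then $Z_{\mathbf v}\cdot v_b=1/m_{v_b}$, and $Z_{\mathbf v}$ is orthogonal to $\sigma$ and to the other components. Also $Z_{\mathbf v}^2=n-\sum d(v_b)$. As the intersection form is unimodular, it follows that $d(v)\in m_v^{-2}\mathbb Z$.

\begin{lemma}\label{cone}
The section $\sigma$ is non-positive if and only if $\sum_b\max d\le n$, where each maximum is over the components of the fibre in $X$.
\end{lemma}
\begin{proof}
The dual of the cone spanned by $\sigma$ and the fibre components is generated by $F$ and the $Z_{\mathbf v}$. If $Z_{\mathbf v}^2\ge0$, choose $n_b\ge d(v_b)$. Then $Z_{\mathbf v}$ is effective and non-negative on its components, hence nef. If $Z_{\mathbf v}^2<0$ it is not nef.
\end{proof}

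The fibre is obtained from its top component by blowups. A component $u_1$ is \emph{free} if it comes from a smooth point of the reduced fibre, lying on $u_0$ say. We regard the top as free, with $u_0$ the point of depth $-1$. The \emph{segment} $[u_0,u_1]$ has length $\mu^{-2}$, where $\mu=m_{u_0}=m_{u_1}$. Every other component $v$ lies inside such a segment, at distance at least $1/(\mu m_v)$ from both ends.

On any $Y$ as above the blowup formula gives
\begin{equation}\label{K}
K_Y+\sum_bF_b^{\rm red}\equiv-2\sigma+(k-2)F+\sum_v m_va(v)\,v .
\end{equation}
Here $a=-s$ at and above the top, and $a$ increases downwards with slope $\mu$ on each segment. Put $\kappa(v)=a(v)-1/m_v$, so that $K\cdot Z_{\mathbf v}=k-2+\sum\kappa(v_b)$. For $v\in(u_0,u_1]$,
\begin{equation}\label{step}
\kappa(v)=a\big(\text{the point }1/(\mu m_v)\text{ above }v\big)\ge a(u_0).
\end{equation}

Let $\Sigma$ be a nonempty set of components of one fibre of $X$. Its \emph{harmonic measure} is the probability measure $h$ on $\Sigma$ for which $\varphi_h(u)=\int s(u\wedge v)\,dh(v)$ takes a constant value $s_\Sigma$ on $\Sigma$. Equivalently, $\sigma+W_h-s_\Sigma F$ is the pullback of $\sigma$ under the contraction of the other components. So $s_\Sigma$ decreases when $\Sigma$ shrinks. The support of $h$ consists of the elements of $\Sigma$ with no other element above them. Let $o$ be the lowest point above all of $\Sigma$, and put $\kappa_\Sigma=\int\kappa\,dh$.

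\begin{lemma}\label{key}
Suppose that $s\ge0$ on all components of the fibre in $X$. Then $s(o)\le2s_\Sigma$. Let $w$ be the point of height $2s_\Sigma$ above $o$. If $|\Sigma|\ge2$, or if $\Sigma=\{v\}$ and $s(v)\ge m_v^{-2}$, then $\kappa_\Sigma\ge a(w)$.
\end{lemma}
\begin{proof}
First let $h=\delta_v$. By \eqref{step} it suffices to have $s(v)\ge1/(\mu m_v)$. If $v$ is not free this follows from $s(u_1)\ge0$. If $v$ is free and $|\Sigma|\ge2$, then $v$ has a free component below it at distance $m_v^{-2}$.

Otherwise at least two branches below $o$ carry mass, and one of them carries at most $1/2$. Along it $\varphi_h$ falls from $s(o)$ by at most $s(o)/2$. This proves the first claim and gives $a(w)\le a(o)$. By \eqref{step} we have $\kappa\ge a(o)$ on the support of $h$, unless $o$ lies inside a segment $[u_0,u_1]$ and the support contains a point $v_1\in(o,u_1]$.

In that case put $s'=s-s(u_1)$. For $v$ in the support let $\bar v=v\wedge u_1$, and let $l_v$ be the distance from $v$ to $\bar v$. Between $\bar v$ and $v$, all multiplicities and all slopes of $a$ are at least $m_{\bar v}$. Also $\mu s'(\bar v)\ge1/m_{\bar v}$ if $\bar v\ne u_1$. Therefore
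\[\kappa(v)\ge a(u_1)-2\mu s'(\bar v)+m_{\bar v}l_v\qquad(v\neq u_1),\]
while $\kappa(u_1)=a(u_1)-1/\mu$. If $v_1=u_1$, let $u$ be the lowest of the other points $\bar v$. The fall of $\varphi_h$ from $u$ to $v_1$ is $h(v_1)s'(u)$. It equals the fall into a side branch at $u$, which is at most $\sum_{\bar v=u}h(v)l_v$. Hence $\sum h(v)m_{\bar v}l_v\ge h(v_1)/\mu$.

Since $\int s(\bar v)\,dh=\varphi_h(v_1)=s_\Sigma$, in all cases
\[\kappa_\Sigma\ge a(u_1)-2\mu(s_\Sigma-s(u_1))\ge a(u_1)-\mu s'(w).\]
The right side is $a(w)$ if $w$ is on the segment. If $w$ is above $u_0$, then $\kappa_\Sigma\ge a(u_0)\ge a(w)$ by \eqref{step}.
\end{proof}

\section{Destabilising a non-positive section}\label{destab}
Let $\sigma$ be non-positive. The case $X=\F_n$ is classical, so assume $k\ge1$. Choose $n_b\ge\max d$, scale $L$ so that $L\cdot F=1$, and put $c_0=L\cdot\sigma$.

We work in one fibre at a time. For $0<j\le1$ let $\Sigma(j)$ be the set of components on which the nef part of the relative Zariski decomposition of $L-(1-j)\sigma$ is positive. It contains all components for $j$ near $1$ and shrinks as $j$ decreases. Write $h(j),s(j),\kappa(j),o(j)$ for its invariants, and fix $v_0\in\Sigma(0^+)$. Differentiating the decomposition in $j$ gives
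\[L\equiv c_0F+\sigma+\sum_b\int_0^1W_{h_b(j)}\,dj .\]
The function $x(j)=\int_j^1s$ is concave. So
\[\Pi=\{(x,j):0\le j\le1,\ 0\le x\le x(j)\}=\{(x,j):0\le x\le x(0),\ 0\le j\le y(x)\}\]
is a convex polygon. Call $\{x=x(j)\}$ its \emph{outer side}.

Let $\hat y$ be a concave, strictly decreasing, piecewise linear function on $[0,x(0)]$ with $\hat y(0)=1$. Assume that $H=-2/\hat y'$ is rational, and that along the outer side $H>s(j)$ and $H\ge s(o(j))$. By Lemma \ref{key}, $\hat y=y$ is allowed; then $H=2s(j)$ wherever $s(j)>0$. Let $w(x)$ be the point of height $H(x)$ above $v_0$, and put
\[f(x,j)=j-\hat y(x)/2,\qquad f(j)=f(x(j),j).\]
The function $f(j)$ is increasing. For $|\ell|\le1/2$, the upper and right boundary of $\Pi\cap\{f\le\ell\}$ consists of an arc of the level set followed by a possibly empty arc of the outer side. Let $\mu_\ell$ be the integral of $\delta_{w(x)}|dj|$ over the first arc plus that of $h(j)|dj|$ over the second. Define
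\[P_\ell=c_0F+(\ell+\tfrac12)\sigma+\sum_bW_{\mu_{b,\ell}},\qquad N_\ell=P_{1/2}-P_\ell .\]

\begin{lemma}\label{Mb}
With $\la=-\ell-1/2$ this is a path, and $M=\sum_bM_b$, where
\[M_b=\int a(w(x))\frac{y(x)}{H(x)}\,dx-\int_0^1\kappa(j)f(j)\,dj-A\int_\Pi f .\]
\end{lemma}
\begin{proof}
Each $P_\ell$ is a positive combination of $F$ and nef classes $Z_{\mathbf v}$. Write $dP_\ell/d\ell=\sigma+\sum m_u\rho(u)\,u$, and let $w$ be the value of $w(x)$ at the end of the first arc.

While that arc ends on the outer side, at level $j$, we have
\[\frac{d\mu_\ell}{d\ell}=\frac{Hh(j)-s(j)\delta_w}{H-s(j)} .\]
Thus $\rho(u)=s(u\wedge v_0)$ unless $u$ is strictly below $w$. Below $w$, the function $\rho$ vanishes on $\Sigma(j)$ and is harmonic elsewhere. By the maximum principle $0\le\rho\le s(\cdot\wedge v_0)$. As $\ell$ decreases, $w$ moves down and $\Sigma(j)$ shrinks, so $\rho$ increases. Afterwards $\rho=s(\cdot\wedge w)$ with $w$ moving up, so $\rho$ continues to increase. Hence $N_\ell$ is effective and convex.

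The support $B$ of $N_\ell$ contains $\sigma$ and the points $w(x)$ of the first arc, but none of the components which carry mass from the second. Since $\rho=H$ at the former and $\rho=0$ at the latter, $P_\ell\cdot dP_\ell/d\ell$ is $c_0$ plus the horizontal lengths of the first arcs. So
\[P_\ell^2/2=c_0(\ell+\tfrac12)+\sum_b{\rm area}\,\{f_b\le\ell\}.\]
By \eqref{K},
\[(K+B)\cdot P_\ell=-c_0+(k-2)(\ell+\tfrac12)+\sum_b\Big(\int_{\rm first}a(w)\frac{dx}H+\int_{\rm second}\kappa\,|dj|\Big),\]
whereas $K\cdot L=-2c_0+k-2+\sum_b\int_0^1\kappa$. Integrate over $\ell$ and subtract half of $K\cdot L+AL^2/2=0$. The terms in $c_0$ and $k-2$ cancel, and the formula remains.
\end{proof}

Let $\tau_b$ be the largest depth of a component of multiplicity one. It is a positive integer, and $\sum\tau_b\le n$.

\begin{lemma}\label{six}
If $\sum\tau_b<n$ then $A\le6$.
\end{lemma}
\begin{proof}
We need $K\cdot L+3L^2\ge0$. This expression is concave on $\{L\cdot F=1\}$ and increases in the direction $F$. So we may take $L=Z_{\mathbf v}$, where it equals
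\[-2+\sum_b\big(1-1/m_{v_b}+(a+s)(v_b)+2s(v_b)\big).\]
Note that $a+s\ge0$. If $d(v_b)\le\tau_b$ for all $b$, then $\sum s(v_b)\ge1$ and we are done. If $d(v_b)>\tau_b$, the way down to $v_b$ leaves the segments with $\mu=1$ at depth at most $\tau_b-1/m_{v_b}$. From there on $a+s$ has slope at least $1$. So the $b$-th term is at least $1+n_b-\tau_b$. Each of the others is at least $n_b-\tau_b$, so their sum is at least $2$.
\end{proof}

\begin{proof}[Proof of \ref{unstable}]
For $\hat y=y$ the function $f$ has mean zero on every vertical chord of $\Pi$. Hence
\begin{equation}\label{W}
M_b=\int_{\{s(j)>0\}}\frac j2\,\big(a(w_j)-\kappa(j)\big)\,dj,
\end{equation}
where $w_j$ has height $2s(j)$. By Lemma \ref{key} the integrand is non-positive, except possibly on a last interval $(0,j_0)$ where $\Sigma(j)=\{v_0\}$ and $0<s(v_0)<m_{v_0}^{-2}$. Near $j=1$ we have $a(w_j)-\kappa(j)=1-n_b$.

\emph{Case 1: $\sum\tau_b<n$.} Some $n_b$ exceeds $1$, which gives a strictly negative contribution. It remains to modify $\hat y$ in the fibres with a bad last interval. Take the least concave majorant of $y$ and of the point $(x(j_0/2),j_0)$, and continue it linearly past this point. It agrees with $y$ up to some vertex $(x(j_1),j_1)$ with $j_1>j_0$. After that it is linear and larger than $y$, with $H>2s(j)$ for $j<j_1$. If $H$ is irrational we decrease it slightly at the end; $M_b$ is continuous in $H$.

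Let $\Pi'$ be the part of $\Pi$ where $x\ge x(j_1)$. Now $f$ has mean zero on the left side of $\Pi'$ and on its last edge, and $f(j)>0$ for $j>j_0$. Integrating $\partial f/\partial x$ gives ${\rm area}(\Pi')/H=\int_0^{j_1}f(j)\,dj$. Since $a$ has slope at least one, Lemma \ref{key} gives $a(w)-\kappa(j)\le2s(j)-H$ for $j_0<j<j_1$, strictly where the integrand of \eqref{W} was negative. So the contribution of $\Pi'$ is at most
\begin{equation}\label{mod}
\int_0^{j_1}(2s(j)-H)f(j)\,dj-A\int_{\Pi'}f=-\int(\hat y-y)\Big(1-\frac{Ay}2\Big)dx .
\end{equation}
By Lemma \ref{six} it suffices to prove $\int(\hat y-y)(3y-j_1)\,dx\le0$.

Rescale so that $j_1=1$ and put $\xi(j)=\hat y(x(j))-j$. Then $\xi(j)=\int(z-j)_+\,d\pi(z)$ for a positive measure $\pi$ on $[j_0,1]$. The equation $\xi(j_0/2)=j_0/2$ says that $\int\omega\,d\pi=1$, where $\omega(z)=2z/j_0-1$. Our integral is a positive multiple of
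\begin{multline*}
4\int_0^1\xi(1+\xi')(3j-1)\,dj\\
=\iint\big(2zz'-3z^2z'+z^3-z^2(1-z)\omega(z')-z'^2(1-z')\omega(z)\big)\,d\pi\,d\pi ,
\end{multline*}
where $z$ denotes the smaller variable and $z'$ the larger. Since $\omega(z)\ge1$ and $\omega(z')\ge2z'/z-1$, the integrand is at most $(1-z')(z^2-z'^2)\le0$. Hence $M<0$.

\emph{Case 2: $\sum\tau_b=n$.} Now $n_b=\tau_b$ is an integer, so $s(v_0)\in m_{v_0}^{-2}\mathbb Z$ and there is no bad interval. Thus $M\le0$, and $M<0$ unless every $n_b$ is $1$. In that event we perturb $\hat y$ in one fibre near $x=0$. There $y=1-x$, $\kappa=-2$ and $a(w)=-H$, so by Lemma \ref{Mb} the change in $M$ is exactly the right side of \eqref{mod}.

If $A\le2$, add a small concave tent function over the first edge. This makes $M$ negative.

If $A>2$, attach the rectangle $[-c_0,0]\times[0,1]$ to $\Pi$, with $y=1$ there, and lower $y$ to $\hat y=1-(x+\eta)/2$ on $|x|\le\eta$. The coefficient of $F$ in $P_\ell$ is now the length of the horizontal top side of $\{f\le\ell\}$. The path starts at $\ell=1/2+\eta/4$. Until $\ell=1/2$ the coefficient of $\sigma$ stays $1$, and $N_\ell$ is a multiple of the exceptional divisor of a weighted blowup of the point where $\sigma$ meets the fibre. The computation in Lemma \ref{Mb} shows that the change in $M$ is still the right side of \eqref{mod}, which is negative for small $\eta$.

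In all cases Lemma \ref{obstruct} applies.
\end{proof}

\section{A lower bound for the Donaldson--Futaki invariant}\label{bound}
Fix an ample class $L$ on a ruled surface, distinct curves $D_i$, each equal to $\sigma$ or contained in a fibre, and numbers $c_i>0$. Given a path, let $N_{\la,t}$ be the smallest divisor on $Y$ which dominates both $N_\la$ and $t\sum c_iD_i$ and for which $P_{\la,t}=L-N_{\la,t}$ is nef. It is convex in $(\la,t)$ and piecewise linear in $t$. The class $P_{\la,t}$ is big for $t$ less than some $t^+(\la)$ and has square zero at $t^+$.

Let $B$ be the support of $N_{\la,t}$. Let $\Gamma\subset B$ consist of the curves along which $N_{\la,t}$ exceeds both constraints. This is the negative part of a Zariski decomposition, so it is contractible and orthogonal to $P_{\la,t}$.

Call $D_i$ \emph{active} at $(\la,t)$ if $t<t^+(\la)$ and $\ord_{D_i}N_{\la,t}=tc_i$. For active $D_i$ contract $\Gamma$ and put
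\[g_i^\la(t)=P_{\la,t}\cdot D_i,\qquad\chi_i^\la(t)=-(K+B)\cdot D_i=2-\deg\Diff_{D_i}.\]
We use the fact that the different is effective and has coefficient less than $1$ only at plt points, through which no other branch of $B$ passes \cite{Kol}. When $\la\ll0$ we omit it from the notation. We make three assumptions about this case.
\begin{itemize}
\item[(a)] $t^+=1$ and $P_1\equiv g_*F$, where $g_*=0$ unless $\sigma$ is one of the $D_i$.
\item[(b)] $D_i$ is active exactly up to a time $T_i$, and $g_i>0$ on $[0,T_i)$.
\item[(c)] All coefficients of the differents are at most $1$.
\end{itemize}
Note that $g_i(T_i)$ is $g_*$ for $D_i=\sigma$ and is zero otherwise.

\begin{lemma}\label{plt}
Let $N\ge0$ have support $B\supset D$, with $L-N$ nef. Contract a negative definite set of other components of $B$ orthogonal to $L-N$. Suppose that $\Diff_D$ has coefficient less than $1$ at $z$. Then near the preimage $\Gamma_z$ of $z$, the divisor $N$ agrees with the smallest $N'\ge(\ord_DN)D$ for which $L-N'$ is nef.
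\end{lemma}
\begin{proof}
The divisor $N-N'$ is effective and does not contain $D$. Its part $E$ supported on $\Gamma_z$ is disjoint from the rest of it, because $z$ is plt. So $E^2=(L-N')\cdot E\ge0$, and $E=0$.
\end{proof}

For active $D_i$ we have $N'\le N_t\le N_{\la,t}$. So at each point of $D_i$ either $N_{\la,t}=N_t$ nearby, or the different for $N_{\la,t}$ is at least $1$. By (c), $\chi_i^\la\le\chi_i$. Clearly $g_i^\la\le g_i$. Define
\[e_i=(\chi_i-\chi_i^\la)-A(g_i-g_i^\la)\]
where $D_i$ is active, and $e_i=0$ elsewhere. The set where $D_i$ is active is convex. So
\[f_i(t)=-\sup\{\la:D_i\text{ is active at }(\la,t)\}\]
is a bounded non-negative convex function on $(0,T_i)$, which we extend by continuity. Since $P_\la$ is big for $\la<0$, we have $\min_i\min f_i=0$.

\begin{prop}\label{lower}
Define $\Theta_i$ by $\Theta_i''=c_i(\chi_i-Ag_i)$, $\Theta_i(0)=0$ and $\Theta_i'(0)=g_i(0)$. There is a function $e_*(\la)\ge0$ such that
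\begin{align*}
M&\ge\sum_i\Big(g_i(0)f_i(0)+\int_0^{T_i}\Theta_i''f_i+g_i(T_i)f_i(T_i)\Big)+\sum_i\iint c_ie_i+\int e_*,\\
J&=\sum_i\int_0^{T_i}c_ig_if_i+\sum_i\iint_{\rm active}c_i(g_i-g_i^\la).
\end{align*}
\end{prop}
\begin{proof}
Fix $\la<0$ and put $\psi(t)=(K_Y+B)\cdot P_{\la,t}$ for $t>0$. This is continuous, since curves enter $B$ with degree zero. The derivative $\partial_tN_{\la,t}$ is the pullback of $\sum_{\rm active}c_iD_i$ under the contraction of $\Gamma$. Hence
\begin{equation}\label{der}
\psi'=\sum_{\rm active}c_i\chi_i^\la,\qquad\partial_t(P_{\la,t}^2/2)=-\sum_{\rm active}c_ig_i^\la .
\end{equation}
Also $\psi(0^+)$ exceeds $(K_Y+B_\la)\cdot P_\la$ by at most the sum of $g_i(0)$ over the $D_i$ which are active at $0^+$.

Suppose that $\psi(t^+)<0$. Then $P=P_{\la,t^+}$ is nef, with $P^2=0$ and $K\cdot P<0$. By the cone theorem $P$ is a multiple of the fibre class $F'$ of a ruling, and $B\cdot F'\le1$. Some $D_i$ which is active just before $t^+$ meets $F'$; otherwise a big class $P_{\la,t}$ would be orthogonal to $F'$. It is the only component of $B$ which does so. Thus $L\cdot F'=t^+c_i$, and $L-t^+c_iD_i$ is not big. By (a) it follows that $t^+=1$, $F'=F$, $D_i=\sigma$ and $\psi(1)\ge-g_*$. Let $e_*$ be $\psi(t^+)+g_*$ if $\sigma$ is active at $1^-$, and $\psi(t^+)$ otherwise. Then $e_*\ge0$.

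Integrating \eqref{der} shows that the integrand of $M$ is at least $e_*+\sum\int c_ie_i\,dt$ minus the total mass of the active intervals for the measures
\[g_i(0)\delta_0+\Theta_i''\,dt+g_i(T_i)\delta_{T_i}.\]
For $\la\ll0$ this is an equality, so these measures have total mass zero. We may therefore replace minus the active mass by the inactive mass. Integration in $\la$ gives the first formula. The second follows in the same way from \eqref{der}.
\end{proof}

\section{Critical surfaces}\label{critical}
Let $(S,\sigma)$ be critical, and let $v=v_b$ be a deepest component of a singular fibre. By Lemma \ref{cone} any other $(-1)$-curve of the fibre could be contracted without making $\sigma$ non-positive. So $v$ is the only $(-1)$-curve and the only deepest component. It is free, and $m_v\ge2$. The fibre is obtained by a sequence of blowups, each on the last exceptional curve, and its components of multiplicity one have depths $0$ and $1$. With $d'_b=d(v_b)-m_{v_b}^{-2}$, criticality says that
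\begin{equation}\label{crit}
n\ge k+1,\qquad\sum_bd(v_b)>n\ge d'_b+\sum_{b'\ne b}d(v_{b'})\quad\text{for all }b .
\end{equation}

In one fibre let $D_1,\dots,D_g$ be the components with three neighbours, in order of depth, and put $D_{g+1}=v$. Write $d_i=d(D_i)$ and $m_i=m_{D_i}=p_1\cdots p_i$, where $p_i\ge2$. A chain of determinant $p_i$ hangs from $D_i$, and its end has depth at least $d_i+p_i/m_i^2$. Since $v$ is strictly deeper,
\begin{equation}\label{twig}
m_i^2(d'-d_i)\ge p_i .
\end{equation}
The curve $v$ comes from $r=m_g^2(d(v)-d_g)\ge p_g+1$ free blowups starting on $D_g$.

Let $D$ be the union of $D_1,\dots,D_g$ over all fibres, together with $\sigma$ if $k\ge3$. Contract the remaining fibre components other than the $v_b$, and also $\sigma$ if $k\le2$. These curves form chains. We obtain a surface $Z$ whose singular points lie on $D$, with $(Z,D)$ log canonical.

On $D_i$ the different is $1$ at a node of $D$, and $1-1/\det$ at any other contracted chain. For $k=1$ the chain containing $\sigma$ has determinant $q=p_1(n-d_1)>p_1$. So $-(K_Z+D)\cdot D_i=\bar\chi_i-\Delta_i$. Here $\Delta_i=1$ for $i<g$ and $\Delta_g=1-1/r$, while $\bar\chi_i=1/p_i$, increased by $1/q$ if $k=i=1$. If $k=g=1$ then $r=p_1q+1$. In all cases $\bar\chi_i<\Delta_i$. For $k\ge3$ we have $-(K_Z+D)\cdot\sigma=2-k<0$.

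Until Proposition \ref{irred} we assume that $D$ is reducible.

\subsection*{The class on the wall}
Given $0<\bar\chi<\Delta$, $\gamma>0$, $\alpha\ge0$ and a small $\eta\ge0$, consider the equations
\begin{equation}\label{E}
\begin{aligned}
(\beta+\bar\chi)U-\gamma-\Delta+\tfrac\alpha2(\beta U^2-\gamma)&=0,\\
\bar\chi U^2-\Delta+\tfrac\alpha3(\beta U^3-\gamma)&=-\eta .
\end{aligned}
\end{equation}

\begin{lemma}\label{solve}
There is a unique solution with $U>1$. It has $\beta>0$ and depends continuously on the data. As $\alpha\to\infty$ we have $U\to1$ and $\beta\to\gamma$. For $\alpha=\eta=0$ we have $\beta=(\gamma+\Delta)\sqrt{\bar\chi/\Delta}-\bar\chi$.
\end{lemma}
\begin{proof}
Put $C=\Delta+\gamma(1+\alpha/2)$. The first equation gives $\beta=(C-\bar\chi U)/(U+\alpha U^2/2)$. The left side of the second becomes
\[U^2\,\frac{\bar\chi+\alpha\bar\chi U/6+\alpha C/3}{1+\alpha U/2}-\Delta-\frac{\alpha\gamma}3 .\]
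This increases with $U$. It is at most $(\bar\chi-\Delta)/3$ at $U=1$ and is positive at $U=C/\bar\chi$. For $U\ge1$ it is at least $(U-1)\alpha\gamma/3-\Delta$. All the claims follow.
\end{proof}

In each fibre choose $\alpha_g\ge0$ and put $\bar d_{g+1}=d(v)$. For $i=g,\dots,1$ solve \eqref{E} with the data $\bar\chi_i,\Delta_i,\alpha_i,\gamma_i$, and define $\bar d_i$, by means of
\[\gamma_i=\frac1{m_i^2(\bar d_{i+1}-d_i)},\qquad\beta_i=\frac1{m_i^2(\bar d_i-d_i)},\qquad\alpha_{i-1}=\alpha_iU_i\frac{c_{i-1}}{c_i}.\]
Here $c_i=m_i\rho(D_i)$, for the following continuous function $\rho$ on the tree. It equals $\bar d_1-d$ above $D_1$, it is a multiple of $\bar d_{i+1}-d$ on $[D_i,D_{i+1}]$, and it is constant on the hanging chains. The ratio $c_{i-1}/c_i$ depends only on $\bar d_i$, so the recursion is well defined.

Put $A_b=-\alpha_1U_1/c_1$. Both $A_b$ and $\bar d_{b,1}$ are continuous in $(\alpha_g,\eta)$ for $\alpha_g\in[0,\infty]$. We have $A_b=0$ exactly when $\alpha_g=0$. We have $A_b=-\infty$ exactly when $\alpha_g=\infty$, and then $\bar d_{b,1}=d(v_b)$.

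\begin{lemma}\label{match}
For small $\eta\ge0$ the parameters can be chosen so that all $A_b$ have a common value $A<0$ and $\sum_b\bar d_{b,1}=n$. As $\eta\to0$, a subsequence of these solutions converges to one with $\eta=0$.
\end{lemma}
\begin{proof}
We first show that $\sum\bar d_{b,1}<n$ when $\eta$ and all $\alpha$ vanish. With $p=p_g$ we have $\beta_g=\sqrt{r/(p(r-1))}-1/p$. So $1/\beta_g\le r-1$, that is $\bar d_g\le d'$, exactly when $pr(r-1)\ge(r-1+p)^2$. As $r>p$, this fails only for $(p,r)=(2,3)$ and $(2,4)$. There $1/\beta_g$ is less than $2.74$ and $3.17$ respectively.

We claim that $\bar d_i<d'$ for $i<g$. Put $\gamma^0=1/(m_i^2(d'-d_i))$ and $x=\sqrt{\bar\chi_i}$. By \eqref{twig}, $\gamma^0\le1/p_i\le1/2$. By the previous paragraph or by descending induction, $1/\gamma_i\le1/\gamma^0+1/5$. So $\gamma_i\ge\gamma^0-1/20$ and
\[\beta_i-\gamma^0=(1+\gamma_i)x-x^2-\gamma^0\ge x\big((1-\gamma^0/x)(1-x)-1/20\big).\]
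Unless $k=i=1$ we have $\gamma^0\le x^2\le1/2$. If $k=i=1$, then $d'=n$, $\gamma^0=1/(p_1q)\le x^2/5$ and $x^2\le5/6$. In both cases the right side is positive, which proves the claim.

Thus $\bar d_{b,1}<d(v_b)$ in every fibre, and \eqref{crit} gives $\sum\bar d_{b,1}<n$ unless every fibre has $g=1$, $p=2$ and $r\in\{3,4\}$. In this last case $d(v_b)=(2+r_b)/4$ and $\sum d(v_b)=n+1/4$. So $\sum(r_b-2)=4(n-k)+1\ge5$. Since $r_b-1/\beta_b>0.26(r_b-2)$, we again get $\sum\bar d_{b,1}<n$.

This inequality persists for small $\eta$. Put $z_b=|A_b|/(1+|A_b|)$, and let $z$ be the nearest point of $[0,1]$ to $k^{-1}\sum z_b+n-\sum\bar d_{b,1}$. The Poincar\'e--Miranda theorem on $[0,\infty]^k$ gives a point where every $z_b$ equals $z$. If $z=0$ then all $\alpha$ vanish and $\sum\bar d_{b,1}\ge n$. If $z=1$ then $\sum d(v_b)\le n$. Both are false, so $0<z<1$ and $\sum\bar d_{b,1}=n$. The same argument applies to a limit as $\eta\to0$.
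\end{proof}

Put $T_1=1$ and $T_{i+1}=T_i/U_i$. In each fibre let $\rho_t=\rho$ for $t<T_{g+1}$, and let $\rho_t=\max(\rho,\rho(D_i))$ for $T_{i+1}<t<T_i$. Set $g_*=(k-2)_+/(2-A)$ and
\[Q_t=\sigma+\sum_um_u\rho_t(u)\,u,\qquad P_t=g_*F+\int_t^1Q_{t'}\,dt',\qquad L^\eta=P_0 .\]
Lemma \ref{match} gives $Q_t\cdot\sigma=0$. Computing slopes, we find
\[g_i(t)=P_t\cdot D_i=c_i\big(\beta_i(T_i-t)_+-\gamma_i(T_{i+1}-t)_+\big).\]
The number $P_t\cdot v$ is a positive multiple of $(T_{g+1}-t)_+$, and $P_t$ is orthogonal to the curves contracted in $Z$. Once $D_{i+1}$ and everything below it have been contracted, the corresponding point of $D_i$ is smooth. So $\chi_i(t)$ is $\bar\chi_i-\Delta_i$ before $T_{i+1}$ and $\bar\chi_i$ after it. Since $\alpha_i=-Ac_iT_{i+1}$, equations \eqref{E} say that
\begin{equation}\label{ends}
\Theta_i'(T_i)=0,\qquad\Theta_i(T_i)=\eta\,c_iT_{i+1}^2/2 .
\end{equation}
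For $k\ge3$ the curve $\sigma$ has $c_\sigma=1$, $g_\sigma=g_*$ and $\Theta_\sigma=g_*t(1-t)$.

\begin{lemma}\label{pos}
For $\eta=0$ we have $g_i>0$ on $[0,T_i)$, and $\Theta_i\ge c\,t(T_i-t)^2$ for some $c>0$.
\end{lemma}
\begin{proof}
On $[T_{i+1},T_i)$ we have $\Theta_i''\ge c_i\bar\chi_i$, so $\Theta_i'<0<\Theta_i$ there. Consider $[0,T_{i+1}]$. If $g_i$ is non-increasing, then $g_i(0)>0$ and $\Theta_i'$ is concave. Otherwise $\Theta_i'$ is convex, with positive integral and negative final value, so again $g_i(0)=\Theta_i'(0)>0$. In both cases $\Theta_i'$ changes sign once.
\end{proof}

So for small $\eta$ the divisors $P_t$ are nef, and they are the nef parts of $L^\eta-t\sum c_iD_i$. The support of $L^\eta$ contains $\sigma$ and whole fibres, so $L^\eta$ is ample on $Z$. By \eqref{der} and \eqref{ends}, our constant $A$ equals $-2K\cdot L^\eta/(L^\eta)^2$.

Choose an effective divisor $E_0$ on $S$, exceptional over $Z$, with $-E_0$ relatively ample. For small $\eps>0$ the class $L^\eta-\eps E_0$ is ample. Its nef parts equal the same $P_t$ after a time $O(\eps)$, and before that only parts of the chains are contracted. So it satisfies (a), (b) and (c). Fix sequences $\eta_\nu\to0$ and $\eps_\nu=o(\eta_\nu)$ such that $L_\nu=L^{\eta_\nu}-\eps_\nu E_0$ converges to a solution $L$ with $\eta=0$.

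\subsection*{Crossing the wall}
\begin{lemma}\label{gap}
Let $P_\nu=L_\nu-N_\nu$ be nef on a surface dominating $S$, where $N_\nu\ge0$ and its support $B_\nu$ contains the preimage of $D\subset Z$. Suppose that $\ord_{D_i}N_\nu\to0$ and $P_\nu\cdot D_i\to L\cdot D_i$ for every component of $D$. Then $\liminf(K+B_\nu)\cdot P_\nu>0$.
\end{lemma}
\begin{proof}
By \eqref{crit} the intersection form of $D$ on $Z$ is not negative semidefinite, while that of every proper subdivisor is. As $D$ is connected, it is the support of an effective divisor $H$ with all $H\cdot D_i>0$. Counting curves shows that $D^\perp$ has rank one, and it is negative definite.

Let $\bar P_\nu,\bar N_\nu$ be the images on $Z$. After passing to a subsequence, $\bar N_\nu$ converges to a pseudoeffective class $\bar N$. Since $\bar P_\nu\cdot D_i\ge P_\nu\cdot D_i$, we have $\bar N\cdot D_i\le0$. Since the coefficients along $D$ tend to zero, equality holds. If $\bar N=0$, log canonicity gives
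\[(K+B_\nu)\cdot P_\nu\ge(K_Z+D)\cdot\bar P_\nu\longrightarrow(K_Z+D)\cdot L,\]
which is positive because $A<0$.

Otherwise $\bar N^2<0$, and $\bar N\cdot G<0$ for a curve $G$ in the negative part of $\bar N$. Then $G\cdot H=0$, so $G$ is disjoint from $D$. Also $G\subset B_\nu$ for large $\nu$. Take a log resolution of $G$ and run the log minimal model program on its reduced preimage. We get a log canonical pair $(\tilde Z,D+\tilde G)$ whose log canonical class $\tilde K$ is positive on the components of $D$ and non-negative on those of $\tilde G$. Moreover $(K+B_\nu)\cdot P_\nu\ge\tilde K\cdot P_\nu$. It suffices to prove that $\tilde K$ is big, for then $\tilde K-\delta D$ is effective for some $\delta>0$.

Write $\tilde K\equiv R+R'$, with $R$ supported on $D$ and $R'$ on $\tilde G$. Let $R_+$ be the sum of the terms of $R$ with positive coefficient. It is nonzero since $R\cdot H>0$, and $R_+^2\ge R\cdot R_+>0$. So $R_+$ has full support, and $R\ge0$.

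Suppose that $C$ spans a $\tilde K$-negative extremal ray. The Picard number is at least two, so $C^2\le0$. The curve $C$ is not in the boundary. It meets $\tilde G$ because $R\ge0$, and it meets $D$ because $\tilde G$ spans $D^\perp$. Adjunction gives $(\tilde K+C)\cdot C\ge0$, a contradiction. So $\tilde K$ is nef.

If $\tilde K^2=0$, log abundance gives a fibration whose fibre $F'$ is proportional to $\tilde K$. Every component of $D$ is horizontal. Since $\tilde K\cdot R'=-\tilde K\cdot R\ne0$, so is some component of $\tilde G$. As $D$ is reducible, $\tilde K\cdot F'\ge-2+3>0$, which is absurd.
\end{proof}

\begin{prop}\label{red}
If $D$ is reducible, then $S$ is cscK and has no holomorphic vector fields.
\end{prop}
\begin{proof}
Otherwise, by Lemma \ref{exist}, each $L_\nu$ has a path with $J=1$ and $M\le\eps_\nu$. We apply Proposition \ref{lower}, noting that $e_i\ge|A|(g_i-g_i^\la)\ge0$. The formula for $J$ bounds the convex functions $f_i$ on compact subintervals of $(0,T_i)$.

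Fix smooth functions $\theta_i$ equal to $0$ near $0$ and to $1$ near $T_i$. Write $\Theta_i=\Theta_i^0+\theta_il_i$, with $l_i$ affine, so that $\Theta_i^0(T_i)=0$ and $(\Theta_i^0)'(T_i)=-g_i(T_i)$. By \eqref{ends}, $l_i=\eta_\nu c_iT_{i+1}^2/2+O(\eps_\nu)$, while $l_\sigma=O(\eps_\nu)$. The bound of Lemma \ref{pos} holds uniformly for $\Theta_i^0$. Integration by parts gives
\begin{equation}\label{final}
\eps_\nu\ge\sum_i\int\Theta_i^0\,df_i'+\sum_i\iint c_ie_i+\int e_*+\sum_i\int(\theta_il_i)''f_i .
\end{equation}
The last sum is $O(\eta_\nu)$, so the other terms tend to zero. Along a subsequence, each $f_i$ therefore converges to an affine function $\phi_i$, locally uniformly and in $L^1$. We have $\sum\int c_ig_i\phi_i=1$. Also $\min_i\min\phi_i=0$, since each $f_i$ lies above its tangent line at the midpoint.

\emph{The $\phi_i$ are all equal.} Otherwise there are $D_i,D_j$ meeting on $Z$ with $\phi_i<\phi_j$ for small $t>0$. So there is a rectangle of pairs $(\la,t)$, with $t$ as small as we like, on which $D_i$ is active and $D_j$ is not. In it choose $\la$ and $t_0<t_1$, with $t_1-t_0$ bounded below, such that all $e_l$ tend to zero at $(\la,t_0)$ and $(\la,t_1)$.

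Let $\mathcal C$ be the chain on $Y$ which leads from $D_i$ to $D_j$ over their common point, including $D_j$ but not $D_i$. At either time put $E=N_{\la,t}-N_t\ge0$. Its coefficient on the first curve of $\mathcal C$ is at most $E\cdot D_i=o(1)$. Push $E$ forward to the model on which only nodes have been blown up. There it has non-positive degree on the inner curves of $\mathcal C$, while the pullback $D_j^*$ from $Z$ has degree zero. So the ratio of their coefficients does not increase along $\mathcal C$, and $E\le o(1)D_j^*$ on $\mathcal C$.

It follows that $N_\la\le N_{\la,t_0}<N_{t_1}$ on $\mathcal C$. Hence $\mathcal C\subset\Gamma$ at time $t_1$. By convexity, the coefficient of $D_j$ in $\partial_tN_{\la,t}$ at $t_1$ is at least $c_j/2$.

Now compute $\psi'(t_1)=-(K+B)\cdot\partial_tN_{\la,t}$ after contracting only $\Gamma\setminus\mathcal C$. By Lemma \ref{plt} an active $D_l$ contributes at most $c_l\chi_l$. An inner curve of $\mathcal C$ meets two other components of $B$, so it contributes at most zero. The coefficient of $D_j$ in $N_{\la,t_1}$ is small. So by Lemma \ref{plt}, over a plt point of $D_j$ there are only curves exceptional over $Z$. Hence the different on $D_j$ is at least its different on $(Z,D)$, and $D_j$ contributes at most $c_j\chi_j(t_1)/2$. This is negative and bounded away from zero. Comparing with \eqref{der} contradicts $e_l\to0$.

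So all $\phi_i$ are restrictions of one affine function $\phi$, which is not constant.

\emph{The slope of $\phi$ is negative.} Suppose that it is positive, and fix a small $t_0>0$. Choose $\la$ with $\phi(t_0/2)<-\la<\phi(t_0)$, and $t\in(t_0/8,t_0/4)$, such that $e_*(\la)$, $\int e_i(\la,\cdot)$ and $e_i(\la,t)$ tend to zero. For large $\nu$ all components are active at $t$, and none is active after $2t_0$. So $g_i^\la(t)=g_i(t)+o(1)$, and \eqref{der} gives $\psi(t)\le Ct_0+o(1)$. Letting $t_0\to0$ slowly contradicts Lemma \ref{gap}.

Finally $\int\theta_i''f_i\to-\phi'>0$. So the last sum in \eqref{final} is at least a positive multiple of $\eta_\nu$. This contradicts $\eps_\nu=o(\eta_\nu)$.
\end{proof}

\subsection*{The irreducible case}
If $k=g=1$, then $S$ is the surface of Example \ref{pq} with $r=pq+1$. The group $\T=\cpx^*$ acts on $\proj(1,p,q)$, fixing the line at infinity $D$ pointwise. Let $S_{p,q}$ be the surface obtained when all $r$ centres lie on the closure of one general orbit.

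Say that a surface has \emph{property $(*)$} if its connected automorphism group is a torus and it has a cscK class at which the Futaki invariant, as a function of the class, is a submersion.

\begin{prop}\label{irred}
The surface $S_{p,q}$ has property $(*)$.
\end{prop}
\begin{proof}
The group $\Aut^0$ preserves the negative curves and fixes three points of $D$, hence all of $D$. So every connected reductive subgroup acts faithfully on a normal line to $D$. Thus $\T$ is a maximal torus, and $\Aut^0=\T$ once a cscK metric exists.

Up to scale, the classes $L$ on $Z$ constructed as above are parametrised by $U>1$, with $\beta=1/(pq)$, $\gamma=1/r$, $\bar\chi=(p+q)/(pq)$ and $\Delta=pq/r$. The first equation of \eqref{E} determines $A$. The Futaki invariant is a nonzero multiple of $\Theta(1)$, that is of
\[R(U)=2\big((p+q+1)U-pq\big)(U^3-\Delta)-3\big((p+q)U^2-pq\Delta\big)(U^2-\Delta).\]
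We have $rR(1)=pq-p-q-1+3/r>0$, and $R''<24-6(p+q+pq)<0$ on $[1,\infty)$. So $R$ has a unique zero, which is simple.

If $(p,q)\ne(2,3)$, then $(p+q)r>(p+q+1)^2$. This gives $R(pq/(p+q+1))<0$, so $A<0$ at the zero and Lemma \ref{pos} applies. If $(p,q)=(2,3)$, then $R(1.03)<0$, and \eqref{E} gives $0<Ag\le2(U-1)<0.06$. So $\Theta''$ is first negative and then positive, and the conclusion of Lemma \ref{pos} still holds. Here the differents in (c) are at most $6/7$, so $\chi-\chi^\la\ge1/7$ whenever $g^\la<g$. In both cases $e\ge c\,(g-g^\la)$ for some $c>0$.

Since the zero is simple, there are ample classes $L'$ on $S_{p,q}$, arbitrarily near $L$, at which the Futaki invariant vanishes and is a submersion. The estimates persist near $L$. For rational classes tending to $L'$, Proposition \ref{lower} gives, as in \eqref{final},
\[M\ge\delta\Big(\int t(1-t)^2\,df'+\iint_{\rm active}(g-g^\la)\Big)-o(1)J .\]
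The order of a weight vector along $D$ is an affine function of its weight. So twisting an invariant filtration adds an arbitrary linear term to $f$ and preserves the double integral. Subtract the tangent line of $f$ at $1/2$. The formula for $J$ then shows that the bracket is at least a positive multiple of $J_\T$. Lemma \ref{exist} gives a cscK metric in $L'$.
\end{proof}

\section{Blowing up}\label{blowup}
\begin{lemma}\label{fixed}
Property $(*)$ is preserved by blowing up a point fixed by $\Aut^0$.
\end{lemma}
\begin{proof}
The torus is unchanged. The Futaki invariant of the blowup is a rational function of the class, and restricts to the old one when the exceptional curve $E$ has area zero. By the implicit function theorem it vanishes, and is a submersion, at classes $L_\eps-\eps E$ with $L_\eps$ tending to the given cscK class. For small $\eps$ these contain extremal metrics, by \cite{APS} in the form given in \cite[Corollary B]{BJT}. These metrics are cscK.
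\end{proof}

\begin{proof}[Proof of \ref{stable}]
The surface $S_6$ has property $(*)$. Indeed, the class with three small equal exceptional areas is extremal by \cite{APS}, and cscK by symmetry. By Stoppa's expansion \cite{Sto}, the Futaki invariant is to first order the Chow weight of the weighted cycle, which is a submersion in the weights. The surfaces of Proposition \ref{red} have property $(*)$ trivially.

Sequences of a fixed number of blowups of a surface are parametrised by a smooth projective variety with a universal family. A torus acting on the surface acts on this variety, and every orbit closure contains a fixed point. So a surface $X$ dominating one of the surfaces just mentioned is an arbitrarily small deformation of an equivariant iterated blowup $X_0$ of it. If $X$ dominates a critical surface with $k=g=1$, we argue in the same way starting from the resolution of $\proj(1,p,q)$. In the limit the first $r$ centres lie on an orbit closure, so $X_0$ is an equivariant iterated blowup of $S_{p,q}$.

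In each case $X_0$ has property $(*)$ by Lemma \ref{fixed}. LeBrun and Simanca \cite{LSim} proved that every small deformation of a cscK manifold whose Futaki invariant has surjective derivative is cscK in some class. So $X$ is cscK.
\end{proof}

\begin{proof}[Proof of \ref{main}]
Since $\proj^2$ is cscK, by \ref{unstable} and \ref{stable} it remains to prove the following. \emph{If $X\ne\proj^2$ has no non-positive section, and dominates neither $S_6$ nor a critical surface, then $X$ is special.} We use induction on the Picard number. Call a ruling \emph{multiple} if it has at least two singular fibres. Choose a ruling $\pi$ of $X$, multiple if possible.

\emph{Some section $\sigma$ of $\pi$ has $\sigma^2\le0$ on every relatively minimal model.} These models are connected by elementary transformations. If none is $\F_0$, their negative sections agree and we are done. Otherwise consider $X\to\F_0$. As $X$ does not dominate $S_6$, the points of $\F_0$ which are blown up lie on one line $\sigma$. If $\pi$ is multiple, this line is a section. If not, no ruling is multiple, so there is only one point and we may take $\sigma$ to be a section.

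Suppose that $\sigma^2>0$ on some model. Such a model can be reached by elementary transformations in one fibre, and the first of them lowers $\sigma^2$. So on the way we meet another copy of $\F_0$ in which this fibre has one centre on $\sigma$ and one off it. The second ruling of this copy is multiple, hence so is $\pi$. There is then a centre on $\sigma$ in another fibre, and $X$ dominates $S_6$. This proves the claim.

Contract $(-1)$-curves in fibres as long as $\sigma$ does not become non-positive. The fibres of the resulting surface $S$ have the form described in section \ref{critical}, with $d(v_b)>1$, and $n\ge k\ge1$. As $S$ is not critical, $n=k$. So $X$ dominates $\F_0$, and its centres lie over one line. If $k\ge2$, contracting one $v_b$ would leave $\sum\max d>n$. Hence $n=k=1$.

Let $X_1$ be the contraction of the $(-1)$-curve $\sigma\subset S$, and let $\varrho$ be its Picard number. The components of the singular fibre give $\varrho$ negative curves on $X_1$. They do not generate its cone of curves, because $Z_{\mathbf v}$ is non-negative on them and has negative square. If $X_1$ is special, so is $X$. Otherwise, by induction, a ruling $\pi_1$ of $X_1$ has a non-positive section. If $\pi_1$ were not multiple, the cone of curves would have only $\varrho$ generators, and these would be our negative curves. So $\pi_1$ is multiple, and therefore so is $\pi$. They differ because $\pi_1$ contracts $\sigma$. Thus $X$ is special.
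\end{proof}

\begin{proof}[Proof of \ref{chow}]
If $X$ is cscK, openness \cite{LSim} gives a rational cscK class, which is asymptotically Chow stable by \cite{Dchow}. Asymptotic Chow stability implies K-semistability \cite{RT2}. A K-semistable polarisation excludes non-positive sections by \ref{unstable}, and then \ref{main} gives a cscK metric.
\end{proof}

\end{document}
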